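\documentclass[11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{hypo}[prop]{Assumption}
\newtheorem{remark}[prop]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\dd}{\,\mathrm d}

\title{On weak monotonicity and the well-posedness\\ of the Prandtl equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the two-dimensional unsteady Prandtl equations for weakly monotone data: the vorticity is nonnegative, but it may vanish to any order, or on open sets. We prove local existence, uniqueness and stability in finite regularity, for a general outer flow. The only condition on the zeros of the vorticity is that the pressure gradient is not adverse near those which lie on the wall. The solution loses one tangential derivative, and we show that this loss is optimal. The proof combines an $L^1$ estimate for an auxiliary unknown with Glaeser's inequality.
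\end{abstract}

\tableofcontents

\section{Introduction}

We are concerned with the Cauchy problem for the Prandtl system
\begin{equation}\label{prandtl}
\left\{\begin{aligned}
&u_t+uu_x+vu_y-u_{yy}+P=0,\qquad v=-\int_0^y u_x\dd y',\\
&u|_{y=0}=0,\qquad \lim_{y\to\infty}u=U,\qquad u|_{t=0}=u_0,
\end{aligned}\right.
\end{equation}
in $D=\T\times[0,\infty)$, where $\T=\mathbb R/2\pi\mathbb Z$. The outer flow $U(t,x)$ is given, and $P=-U_t-UU_x$ is the pressure gradient. The vorticity $\om=u_y$ satisfies
\[
L\om=0,\qquad \om_y|_{y=0}=P,\qquad\text{where } L=\p_t+u\p_x+v\p_y-\p_y^2 .
\]
The term $vu_y$ costs one derivative in $x$. It is known that this can be overcome when $\om$ has a positive lower bound, and that it causes violent instabilities when $\om$ changes sign. We treat the borderline case, in which one knows only that
\[
\om_0=\p_yu_0\ge0 .
\]

\subsection{Background: on strictly monotone boundary layers}

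\subsubsection{The classical cancellation}

The linearization of \eqref{prandtl} at a solution $u$ is
\begin{equation}\label{lin}
Lz+u_xz-\om\Psi_x=0,\qquad \Psi=\int_0^yz\dd y' .
\end{equation}
If $\om>0$, one can remove the term $\om\Psi_x$ by dividing by $\om$ and differentiating in $y$. The function $g=\p_y(z/\om)$ solves
\[
Lg-2(\beta g)_y=0,\qquad \beta=\om_y/\om .
\]
This is the computation of Alexandre, Wang, Xu and Yang \cite{AWXY}; an equivalent cancellation is used by Masmoudi and Wong \cite{MW}. An energy estimate for $g$ requires a bound for $\beta$, and the definition of $g$ requires a bound for $1/\om$. Both are lost when $\om$ vanishes.

\subsubsection{Existence theorems}

Local existence for $\om_0>0$ is due to Oleinik, see \cite{OS}. She used the Crocco transform, in which $u$ replaces $y$ as a variable. In the same variables, global solutions were obtained for $P\le0$ by Xin and Zhang \cite{XZ}; see also \cite{XZZ} and the recent work of Jia, Lei and Yuan \cite{JLY}. The Sobolev theory in physical variables is that of \cite{AWXY,MW}. In \cite{MW} one assumes $\om_0\ge\delta(1+y)^{-\sigma}$, with matching upper bounds, and the life span obtained depends on $\delta$.

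\subsection{Background: on data with critical points}

G\'erard-Varet and Dormy \cite{GVD} showed that \eqref{lin} is ill-posed in Sobolev spaces near a shear flow with a nondegenerate critical point. See \cite{DK} for ill-posedness in Gevrey classes. For data with no sign condition, the best general result is well-posedness in the Gevrey class of order $2$, due to Dietert and G\'erard-Varet \cite{DGV} and extended to three dimensions in \cite{LMY}. In \cite{KMVW}, analyticity is required only in a region containing the critical points.

The closest earlier work is that of Zhu and Wang \cite{ZW}. They obtain local existence and uniqueness in a Sobolev space for data with degenerate critical points and a general outer flow. Strict monotonicity is therefore not necessary. We show that weak monotonicity is sufficient, with no hypothesis on the order of vanishing of $\om_0$ or on the geometry of its zero set.

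\subsection{Current result}

The mechanism is simplest for a shear flow $u(t,y)$ with $U=1$ and $\om>0$. Define $B$ by $LB-2\beta B_y=\Psi$, with zero initial and boundary values, and set $a=z-\om B_x$, $b=B_y$. Then \eqref{lin} becomes
\[
La=0,\qquad Lb-2(\beta b)_y=a .
\]
The singular coefficient $\beta$ is now the drift of a Fokker--Planck equation, so it does not affect the $L^1$ norm. Since $\int\om\dd y=1$, we find
\[
\|z(t)\|_{L^1}\le\|z(0)\|_{L^1}+t\,\|\p_xz(0)\|_{L^1},
\]
however small $\om$ is. When $u$ depends on $x$, the equation for $a$ acquires the term $Kb$, up to a constant factor, where
\begin{equation}\label{K}
K=\om\beta_x=\om_{xy}-\frac{\om_x\om_y}{\om} .
\end{equation}
Glaeser's inequality $|\nabla\om|^2\le C\om$ shows that $K$ is bounded. One more correction of $a$ allows us to treat every tangential derivative of the nonlinear equation in the same way. We can then add a small positive term to $\om_0$, and obtain estimates which do not depend on it.

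\begin{remark}
Several ingredients come from earlier work. Lifting a nonnegative coefficient by a small term, and controlling the derivatives of the resulting weight by Glaeser's inequality {\rm\cite{Gl}}, is a technique from weakly hyperbolic equations {\rm\cite{CN,Mo}}. Without the drift $\beta$, the function $B$ is essentially the auxiliary function of {\rm\cite{DGV}}, and unknowns like our $a$ and $A$ appear in {\rm\cite{LMY}}. Estimates of $L^1$ type are used in Crocco variables in {\rm\cite{XZ,XZZ}}. The horizontal viscosity and the weighted maximum principle follow {\rm\cite{MW}}. The loss of one derivative is familiar from the inviscid equation {\rm\cite{HH}}.
\end{remark}

\section{Main assumptions and results}

We write $\jy=1+y$ and $\p=\p_x$. The norm of $L^p(D)$ is $\|\cdot\|_p$, and $|\cdot|_p$ is the norm of $L^p(\T)$ at a fixed height. If a derivative is a measure, its $L^1$ norm means its total variation. We assume throughout that $U\in C^\infty([0,1]\times\T)$ and $U>0$, and we put
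\[
u_e=U(1-e^{-y}),\qquad w=u-u_e .
\]
We use the quantities
\begin{align*}
N_\sigma(u)&=\max_{j+k\le2}\|\jy^{\sigma+k}\p_x^j\p_y^k\om\|_\infty,\\
E_m(u)&=\|\jy\p^{m-1}w\|_1+\|\jy\p^{m-1}w_y\|_1,\\
M_m(u)&=N_{m+2}(u)+E_m(u)+\|\p^mw\|_1 .
\end{align*}

\begin{hypo}[Regularity and sign]\label{A1}
We have $\om_0\in C^2(D)$, $\om_0\ge0$, and $M_m(u_0)<\infty$ for some integer $m\ge5$. The compatibility conditions
\[
u_0(x,0)=0,\qquad u_0(x,\infty)=U(0,x),\qquad \p_y\om_0(x,0)=P(0,x)
\]
are satisfied.
\end{hypo}

\begin{hypo}[Zeros on the wall]\label{A2}
There is $c_0\in(0,1]$ such that $\om_0(x,0)\ge c_0$ whenever $P(t,x)>0$ for some $t\le c_0$.
\end{hypo}

Assumption \ref{A2} holds if $P\le0$, for instance if $U$ is constant. It also holds for any pressure if $\om_0>0$ on the wall.

Let $\mathcal K_T$ be the class of continuous functions $u$ on $[0,T]\times D$ such that $u_t$ is bounded, $u|_{y=0}=0$, $u\to U$ as $y\to\infty$, and
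\[
[u]_T=\sup_{t\le T}\big(N_7(u(t))+E_5(u(t))\big)<\infty .
\]
No sign condition is included in this definition.

\begin{theo}[Existence and uniqueness]\label{T1}
Under Assumptions {\rm\ref{A1}} and {\rm\ref{A2}}, there is $T>0$, depending only on $U$, $c_0$ and a bound for $M_5(u_0)$, such that \eqref{prandtl} has a unique solution $u\in\mathcal K_T$. It is a classical solution, $\om\ge0$, and
\[
\sup_{t\le T}\big(N_{m+2}(u(t))+E_m(u(t))\big)\le C\big(m,M_m(u_0),c_0,U\big).
\]
\end{theo}

Stability is measured in the norm $\|z\|_{-1}=\inf\{\|f\|_1+\|g\|_1:\ z=f+g_x\}$.

\begin{theo}[Stability]\label{T2}
Let $u$ be as in Theorem {\rm\ref{T1}}. Let $\bar u\in\mathcal K_T$ satisfy the first line of \eqref{prandtl} with a right-hand side $\bar F\in L^1$. Then, for $t\le T$,
\[
\|\bar u(t)-u(t)\|_{-1}\le C\Big(\|\bar u(0)-u_0\|_1+\int_0^t\|\bar F\|_1\dd s\Big),
\]
and $\|\bar u(t)-u(t)\|_\infty\le C\|\bar u(t)-u(t)\|_{-1}^{2/5}$. The constant depends only on $U$, $c_0$ and bounds for $M_5(u_0)$ and $[\bar u]_T$.
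\end{theo}

Theorem \ref{T1} assumes $m$ tangential derivatives of $u_0$ and gives $m-1$ of $u$. This cannot be improved.

\begin{theo}[Optimality of the loss]\label{T3}
Let $U=1$ and $m\ge5$. For large integers $\xi$ there are smooth data $u_0^\xi$ satisfying Assumption {\rm\ref{A1}}, with $M_m(u_0^\xi)$ bounded, whose solutions satisfy
\[
\int_0^\infty\Big|\int_\T u^\xi(t_\xi,x,y)\sin\xi x\dd x\Big|\dd y\ge\frac{\xi^{1-m}}{(\log\xi)^2},\qquad t_\xi=(\log\xi)^{-2}.
\]
In particular $\|\,|\p_x|^{m-1+s}u^\xi(t_\xi)\|_1\to\infty$ for every $s>0$.
\end{theo}

We add some comments on these statements.
\begin{itemize}
\item The profile $u_0(x,\cdot)$ may have plateaus and critical points of infinite order, depending on $x$ in any way. The vorticity may have compact support. The life span does not depend on $m$, so smooth, rapidly decaying data give solutions which are smooth in $x$.
\item Some condition at the wall is needed to preserve the sign of $\om$. Take $U=1-t^2/2$, and $\om_0(y)$ vanishing near $y=0$. The solution formula for the heat equation gives $\om(t,0)<0$ for small $t>0$.
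\item The decay required at infinity is not optimized, and it is stronger than in \cite{MW}. We have not compared our hypotheses in detail with those of \cite{ZW}, and we do not claim that their class of data is contained in ours.
\end{itemize}

\section{Proof of the linear estimate}

\subsection{The lifted system}

Fix a smooth nonincreasing function $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $n\ge2$ put $\chi_n(y)=\chi(y/n)$ and $\Theta_n(y)=\int_0^y(\chi_n-e^{-y'})\dd y'$. For $0<\e\le1$ we consider
\begin{equation}\label{approx}
Lu+P=\e w_{xx},\qquad v=-\int_0^yw_x\dd y'-\Theta_nU_x ,
\end{equation}
with the boundary conditions of \eqref{prandtl}. From now on $L$ is built from this $u$ and this $v$, and $L_\e=L-\e\p_x^2$. The system \eqref{prandtl} corresponds to $\e=0$ and $\Theta_\infty=y-1+e^{-y}$. The truncation makes $v$ bounded, at the price of a divergence
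\[
d=u_x+v_y=(1-\chi_n)U_x .
\]
The vorticity equation is
\begin{equation}\label{vort}
L\om+d\om=\e w_{xxy}=\e(\om_{xx}-U_{xx}e^{-y}),\qquad \om_y|_{y=0}=P .
\end{equation}
The next four lemmas are proved in Section \ref{app}.

\begin{lemma}[Approximate solutions]\label{L1}
There are $c_*=c_*(U)>0$ and data $u_0^n$ such that $\|u_0^n-u_0\|_1\to0$,
\[
\om_0^n\ge\frac{c_*}{n}e^{-y},\qquad \om_0^n(x,0)\ge\tfrac12\om_0(x,0),\qquad M_l(u_0^n)\le C(l,U)(1+M_l(u_0))
\]
for $5\le l\le m$, and \eqref{approx} has a local solution with datum $u_0^n$. This solution is smooth for $t>0$. For all $j$ and all $k\le2$, the function $e^y\p_x^j\p_y^k\om$ is continuous and bounded on compact time intervals. The solution can be continued as long as $t<1$ and
\[
N_*(t)=\max_{j+k\le2}\|e^y\p_x^j\p_y^k\om(t)\|_\infty
\]
remains bounded.
\end{lemma}

Let $\bar N,\bar E\ge1$ be constants, to be chosen in Section \ref{concl}. Until then we consider this solution on an interval $[0,T']$, and assume
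\begin{equation}\label{H}
N_7(u(t))\le\bar N,\quad E_5(u(t))\le\bar E,\quad 0\le t\le T'\le T_0:=\frac{c_0}{8\bar N+4\|U_{xx}\|_\infty}.
\end{equation}
Constants $C$ depend on $\bar N$, $c_0$, $U$ and the order of differentiation, but \emph{not on $n$ or $\bar E$}. Constants $C_n$ may also depend on $n$, $m$, $\bar E$ and $u_0^n$. None of them depends on $\e$ or $T'$.

Since $u-U=-\int_y^\infty\om$ and $|\Theta_n|\le\min(y,2n)$, we have
\begin{equation}\label{basic}
\begin{gathered}
\sum_{j\le2}|\p^jw|\le C\jy^{-6},\qquad |v_y|\le C,\qquad |v|+|v_x|\le C\min(\jy,n),\\
|v_{xx}|\le C\bar E\min(\jy,n).
\end{gathered}
\end{equation}
The last bound uses $\int|\p^3w|_\infty\dd y\le C\|\p^4w\|_1$.

\begin{lemma}[Upper bounds]\label{L2}
We have $N_*(t)\le C_n$. For each $\sigma\ge7$ there is $\Lambda=\Lambda(\sigma,\bar N,\bar E,U)$ such that
\[
N_\sigma(u(t))\le\big(N_\sigma(u_0^n)+C_U\big)e^{\Lambda t},\qquad C_U=1+\|P\|_{C^1}.
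\]
\end{lemma}

\begin{lemma}[Lower bound and Glaeser inequality]\label{L3}
If $\e\le1/C_n$, then $\om\ge e^{-y}/C_n$ and
\[
\om_x^2+\om_y^2\le C\om .
\]
In particular, the function $K$ in \eqref{K} satisfies $|K|\le C$.
\end{lemma}

We set $\kappa=\e w_{xxy}/\om$, so that $L\om=(\kappa-d)\om$.

\begin{lemma}[Choice of $\e$]\label{L4}
There is $\e_n>0$, depending on the same quantities as $C_n$, such that for $\e=\e_n$ Lemma {\rm\ref{L3}} applies and, on $[0,T']$,
\begin{equation}\label{small}
(\e+\|\kappa\|_\infty)\Big(1+\sum_{j=1}^{m+2}\big(\|\jy\p^jw\|_1+\|\jy\p^jw_y\|_1\big)\Big)\le\frac1n .
\end{equation}
\end{lemma}

In the rest of this section and in Sections \ref{secE} to \ref{stab}, we take $\e=\e_n$.

\subsection{The two unknowns}

For an integer $k\ge0$, consider
\begin{equation}\label{link}
Lz+(k+1)u_xz-\om\Psi_x-k\om_x\Psi=F,\qquad\Psi=\int_0^yz\dd y',\qquad z|_{y=0}=0 .
\end{equation}
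For $k=0$ this is the linearized equation. For $k=m$ it will be the equation of $\p^mw$. We assume, with no quantitative bound, that $z_t$, $z_y$, $z_{yy}$ and $\jy^2\p^jz$, $j\le2$, are bounded, and that $F\in L^1$. Define $B$ by
\begin{equation}\label{B}
LB-2\beta B_y+cB=\Psi,\qquad B|_{t=0}=B|_{y=0}=0,\qquad c=ku_x-d,
\end{equation}
and put
\[
a=z-\om B_x-k\om_xB,\qquad b=B_y .
\]

\begin{prop}\label{key}
For $t\le T'$,
\[
\|a(t)\|_1+\|b(t)\|_1\le C\Big(\|z(0)\|_1+\int_0^t\big(\|F\|_1+\|\kappa\|_\infty\|z\|_1\big)\dd s\Big).
\]
\end{prop}

We first explain why $B$ exists. Let $H=L^2(D;\jy^{-2}\dd x\dd y)$. For fixed $n$, the coefficients of \eqref{B} are bounded together with all their $x$-derivatives, and $\p^j\Psi$ is bounded for $j\le2$. Add $-\eta\p_x^2B$ to the left-hand side, perform the energy estimates for $\p^jB$ in $H$, and let $\eta\to0$. This gives a solution with $\p^jB,\ \p^jB_y\in L^2_tH$ for $j\le2$. For $j\le1$, $\p^jB$ then solves a heat equation in $(t,y)$ with source in $L^2_tH$. Hence $\p^jB_t,\ \p^jB_{yy}\in L^2_tH$ for $j\le1$. This regularity justifies the computations below.

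\subsubsection{The equation for $b$}

Write \eqref{B} as
\[
B_t+uB_x+cB-\Psi=b_y+(2\beta-v)b .
\]
The left-hand side vanishes at $y=0$. We differentiate in $y$ and use $c_y=k\om_x-d_y$. This gives
\begin{equation}\label{eqb}
b_t+ub_x-\big(b_y+(2\beta-v)b\big)_y=a-cb+d_yB ,
\end{equation}
with zero flux $b_y+(2\beta-v)b$ at the wall. Precisely, the weak form of this boundary problem is obtained by testing the preceding identity with $-\phi_y$.

\subsubsection{The equation for $a$}

We use the rule $L(fg)=fLg+gLf-2f_yg_y$. Differentiating \eqref{B} and \eqref{vort} in $x$ gives
\begin{align*}
LB_x&=\Psi_x+2\beta b_x+(2\beta_x-v_x)b-(c+u_x)B_x-c_xB,\\
L\om_x&=-(u_x+d)\om_x-v_x\om_y-d_x\om+\e w_{xxxy}.
\end{align*}
Since $c+u_x+d=(k+1)u_x$ and $\om\beta=\om_y$, we obtain
\begin{align}
(L+ku_x)(\om B)&=\om\Psi+\kappa\om B,\label{omB}\\
(L+(k+1)u_x)(\om B_x)&=\om\Psi_x+(2K-\om v_x)b-\om c_xB+\kappa\om B_x,\notag\\
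(L+(k+1)u_x)(\om_xB)&=\om_x\Psi-2Kb+(\e w_{xxxy}-v_x\om_y-d_x\om)B .\notag
\end{align}
Subtract the second identity, and $k$ times the third, from \eqref{link}. Both terms containing $\Psi$ cancel, and
\begin{equation}\label{eqa}
(L+(k+1)u_x)a=F+\big(2(k-1)K+\om v_x\big)b+GB-\kappa(z-a-k\om_xB),
\end{equation}
where
\[
G=\om c_x+k(v_x\om_y+d_x\om-\e w_{xxxy}).
\]
Moreover $a|_{y=0}=0$, $a|_{t=0}=z(0)$ and $b|_{t=0}=0$.

\subsubsection{The $L^1$ estimate}

By Lemma \ref{L3} and \eqref{basic}, the coefficient of $b$ in \eqref{eqa} is bounded by $C$. By \eqref{H}, \eqref{basic} and \eqref{small}, the coefficients of $B$ satisfy
\[
\int_0^\infty\big(|G|_\infty+|\om_x|_\infty+|d_y|_\infty\big)\dd y\le C .
\]
Let $0<\nu\le1$ and $Y_\nu=\int_D(|a|+|b|)e^{-\nu y}$, which is finite. Note that
\[
e^{-\nu y}|B(x,y)|\le\int_0^\infty|b(x,y')|e^{-\nu y'}\dd y' .
\]
We apply Kato's inequality, Lemma \ref{kato} below, to \eqref{eqb} with $\gamma=2\beta-v$. We also apply it to \eqref{eqa} with $\gamma=-v$, after writing $va_y=(va)_y-v_ya$. The result is
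\[
Y_\nu'\le(C+\nu C_n)Y_\nu+\|F\|_1+\|\kappa\|_\infty\|z\|_1 .
\]
The size of $\beta$ enters only through the term $\nu C_n$. Proposition \ref{key} follows by applying Gronwall's lemma and then letting $\nu\to0$. \qed

\section{Nonlinear estimates}

\subsection{The differentiated equation}

\begin{lemma}\label{prod}
Assume \eqref{H}, with any $\e\in(0,1]$. For $k\ge4$, the function $z=\p^kw$ solves \eqref{link} with $F=\e z_{xx}+F_k$. For $p\in\{1,2\}$ and each $y$,
\begin{equation}\label{Fk}
|F_k|_p\le C\Big(|\p^{k-1}w|_p+(1+|\Theta_n|)|\p^{k-1}\om|_p+\ell(y)\Big(1+\int_0^\infty|\p^{k-1}w|_p\dd y'\Big)\Big),
\end{equation}
where $\ell=\jy(e^{-y}+|\om|_\infty)+|w|_\infty+|\om_{xx}|_\infty$.
\end{lemma}

\begin{proof}
The equation for $w$ is
\[
w_t+ww_x+(u_ew)_x+v\om-w_{yy}=\e w_{xx}+f,
\]
where $f=(U_t-U)e^{-y}+UU_x(2e^{-y}-e^{-2y})$. Leibniz's formula gives \eqref{link} with
\begin{align*}
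F_k={}&\p^kf-v\,\p^kU\,e^{-y}-\sum_{j=2}^{k-1}\tbinom kj\p^jw\,\p^{k+1-j}w-\sum_{j=2}^{k+1}\tbinom{k+1}j\p^ju_e\,\p^{k+1-j}w\\
&+\sum_{j=1}^{k-2}\tbinom kj\p^{k-j}\om\int_0^y\p^{j+1}w\dd y'+\Theta_n\sum_{j=1}^k\tbinom kj\p^{j+1}U\,\p^{k-j}\om .
\end{align*}
We use the Gagliardo--Nirenberg product inequality on $\T$:
\[
|\p^ig\,\p^jh|_p\le C\big(|g|_\infty|\p^{i+j}h|_p+|h|_\infty|\p^{i+j}g|_p\big).
\]
In the first sum take $g=h=w_{xx}$. In the third take $g=\om_{xx}(\cdot,y)$ and $h=w_{xx}(\cdot,y')$. In both cases $i+j=k-3$, and \eqref{basic} controls $w_{xx}$. The other two sums are linear, and are bounded by Poincar\'e's inequality in $x$.
\end{proof}

We have $\ell\le C\jy^{-6}$. Also, for $\lambda\ge1$,
\[
|\p^{m-2}\om|_1\le\lambda^{-1}|\p^{m-1}\om|_1+C\lambda^{m-2}|\om|_1 .
\]
Taking $\lambda=\jy$ gives $\|\jy^2\p^{m-2}\om\|_1\le C(1+E_m+N_{m+2})$. Therefore \eqref{Fk} implies
\begin{equation}\label{Fm}
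\|F_m\|_1+\|\jy F_{m-1}\|_1\le C(1+E_m+N_{m+2}).
\end{equation}

\subsection{Estimate of $E_m$}\label{secE}

The right-hand side of \eqref{Fm} contains a $y$-derivative of $\p^{m-1}w$. We recover it with the following lemma, proved in Section \ref{parab}.

\begin{lemma}[Smoothing in $L^1$]\label{smooth}
Suppose that $g$, $g_t$, $g_x$, $g_y$ and $g_{yy}$, multiplied by $e^{y/2}$, belong to $L^2((0,T')\times D)$, and that
\[
g_t+Ug_x+vg_y-g_{yy}=R,\qquad g|_{y=0}=0 .
\]
Then
\[
\|g(t)\|_1+\|g_y(t)\|_1\le C\Big(\|g(0)\|_1+\|g_y(0)\|_1+\int_0^t(t-s)^{-1/2}\|R(s)\|_1\dd s\Big).
\]
\end{lemma}

\begin{prop}\label{main}
Let $5\le l\le m$. On $[0,T']$ we have $E_l(u(t))\le C^\sharp$, where $C^\sharp$ depends only on $l$, $\bar N$, $c_0$, $U$ and bounds for $M_l(u_0)$ and $\sup_{t\le T'}N_{l+2}(u(t))$.
\end{prop}

\begin{proof}
It suffices to treat $l=m$, since \eqref{small} implies the same bound for smaller $m$. In this proof, $C$ may depend on all the quantities just listed.

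Apply Proposition \ref{key} with $k=m$ and $z=\p^mw$, and put $Y=\|a\|_1+\|b\|_1$. By \eqref{small} and \eqref{Fm},
\begin{equation}\label{Y}
Y(t)\le C\Big(1+\int_0^tE_m\dd s\Big).
\end{equation}
Let $Z=\p^{m-1}w$ and $A=Z-\om B$. Then $A_x=a+(m-1)\om_xB$, and hence
\begin{equation}\label{Ax}
\|A_x\|_1+\|\jy\om B\|_1+\|\jy(\om B)_y\|_1\le CY .
\end{equation}
Subtract \eqref{omB} from the equation of $Z$, given by Lemma \ref{prod} with $k=m-1$. Since $\p_x\int_0^yZ=\Psi$, the terms $\om\Psi$ cancel:
\[
(L+mu_x)A=F_{m-1}+\e Z_{xx}+(m-1)\om_x\int_0^yZ\dd y'-\kappa\om B .
\]
Thus $\|\jy LA\|_1\le C(1+E_m+Y)$.

The function $g=\jy A$ satisfies the hypotheses of Lemma \ref{smooth}, with
\[
R=\jy LA-\jy(u-U)A_x+vA-2A_y .
\]
Here $\jy|u-U|\le C$ and $|v|\le C\jy$. So \eqref{Ax} gives $\|R\|_1\le C(1+E_m+Y)$. We also have $A(0)=\p^{m-1}w(0)$. Combining Lemma \ref{smooth}, \eqref{Y} and \eqref{Ax}, we get
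\[
(E_m+Y)(t)\le C\Big(1+\int_0^t(t-s)^{-1/2}(E_m+Y)(s)\dd s\Big).
\]
The left-hand side is bounded for fixed $n$. Gronwall's lemma for this integrable kernel concludes the proof.
\end{proof}

\subsection{Conclusion of the existence proof}\label{concl}

We choose the constants in the following order.
\begin{enumerate}
\item Take $\bar N\ge2(\sup_nN_7(u_0^n)+C_U)$, depending only on $U$ and a bound for $M_5(u_0)$.
\item Let $C^\sharp\ge1$ be the constant of Proposition \ref{main} for $l=5$, with $\bar N$ as the bound for $N_7$. Increase it so that $C^\sharp\ge\sup_nE_5(u_0^n)$, and put $\bar E=2C^\sharp$.
\item Take $T\le T_0$ such that $e^{\Lambda T}\le3/2$, where $\Lambda$ is given by Lemma \ref{L2} with $\sigma=7$.
\item For each $n$, take $\e=\e_n$ from Lemma \ref{L4}. Call the solution $u^n$.
\end{enumerate}
The functions $N_7(u^n(t))$ and $E_5(u^n(t))$ are continuous in $t$, by Lemma \ref{L1} and exponential decay. If \eqref{H} holds on $[0,T']$ with $T'\le T$, then Lemma \ref{L2} and Proposition \ref{main} give
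\[
N_7\le\tfrac34\bar N,\qquad E_5\le\tfrac12\bar E,\qquad N_*\le C_n .
\]
By continuation, $u^n$ exists and satisfies \eqref{H} on $[0,T]$. Lemma \ref{L2} then bounds $N_{m+2}(u^n)$, and Proposition \ref{main} bounds $E_m(u^n)$, uniformly in $n$.

By \eqref{vort}, $\om^n_t$ is uniformly bounded. Along a subsequence, $\om^n$ and $\nabla\om^n$ therefore converge uniformly, and $u^n$, $u^n_x$ and $v^n$ converge locally uniformly. Since $\Theta_n=\Theta_\infty$ on $[0,n]$ and $\e_n\to0$, the limit $u$ is a classical solution of \eqref{prandtl}. It satisfies $\om\ge0$, and inherits the bounds for $N_{m+2}$ and $E_m$ by weak lower semicontinuity. Dominated convergence gives $\|u^n(t)-u(t)\|_1\to0$.

\subsection{Stability and uniqueness}\label{stab}

We prove Theorem \ref{T2} for the solution $u$ just constructed. Uniqueness in Theorem \ref{T1} is the case $\bar F=0$, $\bar u(0)=u_0$. Constants may now depend on $[\bar u]_T$ and $\bar E$.

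The difference $z=\bar u-u^n$ solves \eqref{link} with $k=0$ and
\[
F=\bar F-zz_x+\Psi_xz_y+(\Theta_\infty-\Theta_n)U_x\bar u_y-\e_nw^n_{xx}.
\]
The last two terms tend to $0$ in $L^1(D)$, uniformly in $t$. We claim that
\begin{equation}\label{quad}
\|zz_x\|_1+\|\Psi_xz_y\|_1\le C\|z\|_{-1}.
\end{equation}
Convolve in $x$ at scale $1/\lambda\le1$, with a kernel of integral one whose moments of order $1,2,3$ vanish. This gives
\[
\|z\|_1+\|z_x\|_1\le C\big(\lambda^2\|z\|_{-1}+\lambda^{-3}\|\p^4z\|_1\big).
\]
Both norms on the right are bounded. Optimizing in $\lambda$,
\[
\|z\|_1+\|z_x\|_1\le C\|z\|_{-1}^{3/5}.
\]
The same bound holds for $\sup_x\int|z|\dd y$. Next we use the Landau--Kolmogorov inequality $\|h'\|_{L^1}\le C\|h\|_{L^1}^{2/3}\|h'''\|_{L^1}^{1/3}$ on the half-line. Since $|z_{yyy}|\le C\jy^{-9}$, it yields
\begin{equation}\label{sup}
\|z\|_\infty\le\sup_x\int_0^\infty|z_y|\dd y\le C\|z\|_{-1}^{2/5}.
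\end{equation}
The left-hand side of \eqref{quad} is at most $2\|z_x\|_1\sup_x\int|z_y|\dd y$, and the claim follows.

Now $z=(a-\om^n_xB)+(\om^nB)_x$, so that $\|z\|_{-1}\le C(\|a\|_1+\|b\|_1)$. Proposition \ref{key}, \eqref{small} and \eqref{quad} give
\[
\|z(t)\|_{-1}\le C\Big(\|z(0)\|_1+\int_0^t\big(\|\bar F\|_1+\|z\|_{-1}\big)\dd s\Big)+o(1).
\]
We apply Gronwall's lemma and let $n\to\infty$, here and in \eqref{sup}. Theorems \ref{T1} and \ref{T2} are proved. \qed

\subsection{The loss of one derivative}

We prove Theorem \ref{T3} by perturbing a plateau. The perturbation displaces the layer above it, and the displacement is one derivative rougher than the perturbation.

Choose a smooth $\varphi$ equal to $0$ on $[0,4]$ and to $1$ on $[5,\infty)$, with $\varphi'>0$ on $(4,5)$. Choose $f\in C_c^\infty(1,2)$ with $\int f=1$, and $g\in C_c^\infty(0,19/4)$ with $g'\ge|f'|$ on $[0,9/2]$. Put $\eta=\xi^{-m}$ and
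\[
u_0^\xi=\varphi(y)+\eta\big(g(y)+f(y)\cos\xi x\big).
\]
For large $\xi$ these data are nondecreasing in $y$, and $M_m(u_0^\xi)$ is bounded. Assumption \ref{A2} is void since $P=0$.

Let $u_s,g_s,f_s,q$ solve the heat equation on the half-line, with zero Dirichlet condition and data $\varphi,g,f,\varphi'$ respectively. Put $\om_s=\p_yu_s$ and
\[
\bar u=u_s+z,\qquad z=\eta\big(g_s+f_s\cos\xi x-\xi t\,q\sin\xi x\big).
\]
Then $\bar u(0)=u_0^\xi$, and $[\bar u]_T$ is bounded because $\eta\xi^5\le1$. The residual of $\bar u$ in \eqref{prandtl} is
\[
\bar F=\eta\xi\sin\xi x\Big(\om_s\int_0^yf_s-q-u_sf_s\Big)+\eta\xi^2t\cos\xi x\Big(\om_s\int_0^yq-u_sq\Big)+zz_x+\bar vz_y .
\]
By the heat kernel formula and the location of the supports, each of the following is $O(e^{-c_1/t})$ for some $c_1>0$:
\[
\int_0^\infty|\om_s-q|,\qquad\sup_{y\le3}\big(|u_s|+|\om_s|+|q|\big),\qquad\int_3^\infty|f_s|,\qquad\sup_{y\ge3}\Big|1-\int_0^yf_s\Big| .
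\]
Hence both brackets in $\bar F$ are $O(e^{-c_1/t})$ in $L^1_y$. The quadratic terms are $O(\eta^2\xi^3)$ in $L^1$. So $\|\bar F\|_1\le C\eta\xi^{-2}$ for $t\le t_\xi$, and Theorem \ref{T2} gives $\|\bar u-u^\xi\|_{-1}\le C\eta\xi^{-2}$ at $t=t_\xi$. Therefore
\[
\int_0^\infty\Big|\int_\T u^\xi(t_\xi)\sin\xi x\dd x\Big|\dd y\ge\pi\eta\xi t_\xi\int_0^\infty q(t_\xi)\dd y-C\eta\xi^{-1}\ge\eta\xi t_\xi
\]
for large $\xi$, since $\int q(t_\xi)\to1$. \qed

\section{Appendices: Glaeser's inequality, parabolic lemmas and the lifted system}\label{app}

\subsection{Positivity and Glaeser's inequality at a wall}

\begin{proof}[Proof of Lemma {\rm\ref{L3}}]
At $y=0$, equation \eqref{vort} gives $|\om_t|\le2\bar N+\|U_{xx}\|_\infty$. By Assumption \ref{A2}, Lemma \ref{L1} and the definition of $T_0$,
\begin{equation}\label{wall}
\om(t,x,0)\ge c_0/4\qquad\text{whenever }P(t,x)>0 .
\end{equation}
Let $\delta=\min(c_*/2n,\,c_0/8)$, and let $\mu\le C_n$ be a constant with $\mu\ge\|v\|_\infty+\|d\|_\infty+2$. The function $\underline\om=\delta e^{-\mu t}/\cosh y$ satisfies $(L_\e+d)\underline\om\le-\underline\om$. If $\e\|U_{xx}\|_\infty\le\delta e^{-\mu}$, then \eqref{vort} gives
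\[
(L_\e+d)(\om-\underline\om)\ge0 .
\]
The difference $\om-\underline\om$ is nonnegative at $t=0$. At each point of the wall, either it is positive by \eqref{wall}, or its $y$-derivative equals $P\le0$. The maximum principle and Hopf's lemma give $\om\ge\underline\om$.

Taylor's formula gives $0\le\om+h\om_x+\bar Nh^2/2$ for all real $h$. Hence $\om_x^2\le2\bar N\om$. The same argument in $y$, with $h\ge0$, gives $\om_y^2\le2\bar N\om$ wherever $\om_y\le0$.

Suppose that $\om_y(y)>0$, and let $y_1\ge0$ be minimal such that $\om_y>0$ on $(y_1,y]$. Then
\[
\om_y(y)^2=\om_y(y_1)^2+2\int_{y_1}^y\om_y\om_{yy}\le\om_y(y_1)^2+2\bar N\om(y).
\]
Either $\om_y(y_1)=0$, or $y_1=0$ and $P>0$. In the second case \eqref{wall} gives $\om_y(0)^2\le C\om(0)\le C\om(y)$.
\end{proof}

\subsection{Two parabolic lemmas}\label{parab}

\begin{lemma}[Kato's inequality]\label{kato}
Let $\alpha$, $\alpha_x$ and $\gamma$ be bounded. Let $g,g_x,g_y,R\in L^2_tH$, and suppose that
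\[
g_t+\alpha g_x-(g_y+\gamma g)_y=R
\]
weakly, with either $g=0$ or $g_y+\gamma g=0$ on the wall. Then, for $\nu>0$, in the sense of distributions,
\[
\frac{\dd}{\dd t}\int_D|g|e^{-\nu y}\le\big(\|\alpha_x\|_\infty+\nu\|\gamma\|_\infty+\nu^2\big)\int_D|g|e^{-\nu y}+\int_D|R|e^{-\nu y}.
\]
\end{lemma}

\begin{proof}
Test the equation with $S'(g)e^{-\nu y}$, where $S(g)=(g^2+\eta^2)^{1/2}-\eta$. The diffusion contributes
\[
\int_DS''(g)g_y^2e^{-\nu y}+\nu\int_\T S(g)|_{y=0}-\nu^2\int_DS(g)e^{-\nu y}
\]
to the left-hand side, and the first two terms are nonnegative. The drift contributes
\[
\int_D\gamma gS''(g)g_ye^{-\nu y}-\nu\int_D\gamma gS'(g)e^{-\nu y}.
\]
The first of these integrals tends to $0$ with $\eta$, because $|gS''(g)|\le1$ and $gS''(g)\to0$ pointwise. Integrate the transport term by parts in $x$, and let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Lemma {\rm\ref{smooth}}]
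The bound for $\|g\|_1$ follows from Lemma \ref{kato} and $|v_y|\le C$. For $g_y$, we change the variable $x$ by the flow of $U$, whose Jacobian is bounded above and below. This removes the term $Ug_x$, so we may work in $(t,y)$ with $x$ fixed. The functions $v$ and $v_y$ are bounded and Lipschitz in $(t,y)$.

Let $\phi_0\in C_c^\infty(0,\infty)$ with $|\phi_0|\le1$. Solve, for $s\le t$,
\[
\phi_s+v\phi_y+\phi_{yy}=0,\qquad\phi_y|_{y=0}=0,\qquad\phi|_{s=t}=\phi_0 .
\]
Then $|\phi|\le1$. The function $\psi=\phi_y$ solves $\psi_s+(v\psi)_y+\psi_{yy}=0$ and vanishes at the wall.

We use Bernstein's method. Put $\tau=t-s\le1$ and $\mathcal P=\p_\tau-v\p_y-\p_y^2$. Then
\[
\mathcal P\phi^2=-2\psi^2,\qquad\mathcal P(\tau\psi^2)\le(1+2\|v_y\|_\infty)\psi^2 .
\]
So $\tau\psi^2+(1+\|v_y\|_\infty)\phi^2$ is a bounded subsolution with zero normal derivative. It follows that $|\psi|\le C\tau^{-1/2}$.

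Finally $\frac{\dd}{\dd s}\int g\psi\dd y=\int R\psi\dd y$, that is,
\[
\int g_y(t)\phi_0\dd y=\int g_y(0)\phi(0)\dd y-\int_0^t\!\!\int R\psi\dd y\dd s .
\]
Take the supremum over $\phi_0$ and integrate in $x$.
\end{proof}

\subsection{Construction and bounds for the lifted system}

\begin{proof}[Proof of Lemma {\rm\ref{L1}}]
\emph{The data.} Write $U_0$ and $P_0$ for the values of $U$ and $P$ at $t=0$. Take $\zeta\in C_c^\infty([0,1))$ equal to $y^2/2$ near $0$. For a large fixed $\mu$, the function
\[
u_*=U_0(1-e^{-y})+(P_0+U_0)\mu^{-2}\zeta(\mu y)
\]
satisfies the three compatibility conditions, and $\p_yu_*\ge2c_*e^{-y}$ for some $c_*>0$.

The function $\tilde u=U_0+\chi_n(u_0-U_0)$ satisfies the same conditions. It is nondecreasing in $y$, because $\chi_n'\le0$ and $u_0\le U_0$. Set
\[
u_0^n=u_*+(1-1/n)J(\tilde u-u_*),
\]
where $J$ is a mollifier in $x$. The compatibility conditions still hold. Since $e^y\p_y(\tilde u-u_*)$ is Lipschitz in $x$, uniformly in $y$, we can take $J$ so close to the identity that
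\[
\big|\om_0^n-(1-1/n)\p_y\tilde u-\p_yu_*/n\big|\le c_*e^{-y}/n .
\]
This gives both lower bounds and the convergence in $L^1$. The bound for $M_l$ follows from $|\chi_n^{(j)}|\le C\jy^{-j}$. All the derivatives $\p_x^j\p_y^k\om_0^n$, $k\le2$, are continuous and $O(e^{-y})$.

\emph{The solution.} For $r\ge2$, let $X_r$ be the space of functions $f$ such that $e^y\p_x^j\p_y^kf$ is bounded and continuous for $j+k\le r$, $k\le2$. Define $X_r'$ in the same way with $j+k\le r-1$, $k\le1$. Let $S(t)$ be the Neumann semigroup of $\p_y^2+\e\p_x^2$. By the reflection formula, for $t\le1$ it is bounded on $\{f\in X_r:\ f_y|_{y=0}=0\}$, and
\[
\|S(t)f\|_{X_r}\le C(\e,r)\,t^{-1/2}\|f\|_{X_r'} .
\]
Indeed, one derivative is put on the kernel, a $y$-derivative if there is one. For $k=2$ one first uses $\p_yS=S_{\rm Dir}\p_y$, where $S_{\rm Dir}$ is the Dirichlet semigroup.

Given $\om$, define $u=U-\int_y^\infty\om$, and define $v$ by \eqref{approx}. The map $Q(\om)=u\om_x+v\om_y+d\om$ is Lipschitz on bounded sets from $X_r$ to $X_r'$. For $r\ge3$, Leibniz's formula gives
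\[
\|Q(\om)\|_{X_r'}\le C(n,r,U)\big(1+\|\om\|_{X_{r-1}}\big)\|\om\|_{X_r}.
\]
The unknown $\om+Pe^{-y}$ has zero Neumann data. A contraction argument in Duhamel's formula solves \eqref{vort} in every $X_r$. By the last inequality and induction on $r$, all these norms stay finite as long as the $X_2$ norm, which is $N_*$, stays bounded. Smoothness for $t>0$ follows from the Schauder estimates.

It remains to recover \eqref{approx}. The function $Lu+P-\e w_{xx}$ has zero $y$-derivative by \eqref{vort}, and tends to $0$ as $y\to\infty$. So it vanishes. At $y=0$ this says that $h=u|_{y=0}$ solves $h_t+hh_x=\e h_{xx}$. Since $h(0)=0$, we have $h=0$.
\end{proof}

\begin{proof}[Proof of Lemma {\rm\ref{L2}}]
Let $\vartheta_k$ denote either $\jy^{-\sigma-k}$ or $e^{-y}$, and put
\[
N(t)=\sup_{s\le t}\max_{j+k\le2}\|\p_x^j\p_y^k\om(s)/\vartheta_k\|_\infty<\infty .
\]
Below, $\Lambda_1$ depends on $\sigma,\bar N,\bar E,U$. For the exponential weight it also depends on $n$, and we take $\sigma=7$.

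By \eqref{H}, \eqref{basic} and $v_y=d-u_x$, we have for $i+l\le2$
\[
|\p_x^i\p_y^lu|+|\p_x^i\p_y^ld|\le\Lambda_1\jy^{-l},\qquad|\p_x^i\p_y^lv|\le\Lambda_1\jy^{1-l}.
\]
These derivatives of $v$ are also bounded by $C_n$. Let $f=\p_x^j\p_y^k\om$ with $j+k\le2$. Differentiating \eqref{vort} gives
\[
|L_\e f|\le\Lambda_1(1+N)\vartheta_k,\qquad\text{and also}\qquad|L_\e\vartheta_k|\le\Lambda_1\vartheta_k .
\]
On the wall, $f=\p^jP$ if $k=1$, and $f_y=\p^jP$ if $k=0$. If $k=2$, the $y$-derivative of \eqref{vort} gives
\[
f_y=P_t+\om\om_x-\e(P_{xx}+U_{xx})\qquad\text{at }y=0 .
\]
So for $k=0,2$ we have $|f_y|\le\Gamma=\Gamma(\bar N,U)$ on the wall.

Put $\mu=\Gamma+\sigma+2$ and $q=\Gamma\mu^{-1}e^{-\mu y}$. Then $q\le\vartheta_k$ and $q_y(0)=-\Gamma$. After increasing $\Lambda_1$, we also have $|L_\e q|\le\Lambda_1\vartheta_k$. Define $\lambda(t)$ by
\[
\lambda'=\Lambda_1(\lambda+2+N),\qquad\lambda(0)=N(0)+\|P\|_{C^1}.
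\]
The functions $q+\lambda\vartheta_k\pm f$ are bounded supersolutions of $L_\e$, nonnegative at $t=0$. On the wall they are nonnegative if $k=1$, and have a nonpositive $y$-derivative if $k=0,2$. By the maximum principle they are nonnegative. Thus $N\le1+\lambda$, and $(1+\lambda)'\le3\Lambda_1(1+\lambda)$. The lemma follows with $\Lambda=3\Lambda_1$.
\end{proof}

\begin{proof}[Proof of Lemma {\rm\ref{L4}}]
We take $\e$ small enough for Lemma \ref{L3}. Together with Lemma \ref{L2}, it shows that $\beta$, $\om_x/\om$ and $L_\e\om/\om$ are bounded by $C_n$, and that $\|\kappa\|_\infty\le\e C_n$. It is therefore enough to prove that, for $k=m+2$, $z=\p^kw$ and $\e\le1/C_n$,
\begin{equation}\label{top}
\|e^{y/2}z\|_2+\|e^{y/2}z_y\|_2\le C_n .
\end{equation}
Poincar\'e's inequality in $x$ then bounds the sum in \eqref{small} by $C_n$, and we choose $\e_n$ accordingly. Since constants may now depend on $n$, we can use the classical cancellation.

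Put $h=z/\om$, $g=h_y$ and $\rho=e^{-y/2}$. As $h$ vanishes on the wall, $\|\rho h\|_2\le2\|\rho g\|_2$ and $\|\rho h_x\|_2\le2\|\rho g_x\|_2$. The left-hand side of \eqref{top} is thus at most $C_n\|\rho g\|_2$. By Lemma \ref{prod},
\[
h_t+(uh_x-\Psi_x)-h_{yy}-\e h_{xx}=R,
\]
where
\[
R=(2\beta-v)g+2\e\frac{\om_x}{\om}h_x-\frac{L_\e\om}{\om}h+\frac{F_k-(k+1)u_xz+k\om_x\Psi}{\om}.
\]
We use \eqref{Fk} with $p=2$, $|\Theta_n|\le2n$ and $\ell\le C_n\jy e^{-y}$. This gives
\[
\|\rho R\|_2\le C_n\big(1+\|\rho g\|_2+\e\|\rho g_x\|_2\big).
\]
Multiply the equation by $-(\rho^2g)_y=\rho^2(g-g_y)$ and integrate. The functions $h_t$, $h_{xx}$ and $uh_x-\Psi_x$ vanish on the wall, and
\[
(uh_x-\Psi_x)_y=ug_x-\om_xh .
\]
Integration by parts yields
\[
\frac12\frac{\dd}{\dd t}\|\rho g\|_2^2+\|\rho g_y\|_2^2+\e\|\rho g_x\|_2^2\le C\|\rho g\|_2^2+\big(\|\rho g\|_2+\|\rho R\|_2\big)\big(\|\rho g\|_2+\|\rho g_y\|_2\big).
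\]
All terms are finite by Lemma \ref{L1}, and the time derivative is justified by mollifying $h$ in time. For $\e\le1/C_n$, the terms in $g_x$ and $g_y$ on the right are absorbed. Gronwall's lemma gives \eqref{top}.
\end{proof}

\end{document}
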